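\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{property}[theorem]{Property}
\newtheorem*{conjecture}{Fried conjecture for Anosov flows}
\newtheorem*{claim}{Claim}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Time Changes of Anosov Flows and the Fried Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37C30, 37D20, 57Q10. Secondary: 58J52.}
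\keywords{Anosov flows, Ruelle zeta function, Reidemeister torsion.}

\begin{abstract}
We disprove the Fried conjecture for Anosov flows in every dimension at least three. For a fixed acyclic unitary character, the modulus at zero of the Ruelle zeta function can be given any positive value by a time change of the flow. In dimension at least four the flows are real analytic and volume preserving, and the zeta function can also have a zero or a pole at the origin.
\end{abstract}
\maketitle

\section{Introduction}

This article is about whether the closed orbits of an Anosov flow, counted with their periods, compute the Reidemeister torsion of the manifold. The torsion does not know how fast the orbits are traversed. We show that the proposed count does.

Let $X$ generate a smooth Anosov flow on a closed oriented manifold $\M$, with orientable stable and unstable bundles. Let $\rho$ be a unitary representation of $\pi_1(\M)$. The \emph{Ruelle zeta function} is
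$$\zeta_{X,\rho}(s)\ =\ \prod_\gamma \det\big(I-\rho(\gamma)e^{-s\ell(\gamma)}\big),$$
where $\gamma$ runs over the primitive closed orbits and $\ell(\gamma)$ is the period. The product converges for $\operatorname{Re}s$ large and continues meromorphically to $\CC$ \cite{GLP13,DZ16,DGRS20}. We say that $\rho$ is \emph{acyclic} if $H^*(\M;\rho)=0$. In that case the Reidemeister torsion $\tau_\rho(\M)>0$ is defined.

\begin{conjecture}
If $\rho$ is acyclic, then $\zeta_{X,\rho}$ has neither a zero nor a pole at $s=0$, and $|\zeta_{X,\rho}(0)|^{\pm1}=\tau_\rho(\M)$.
\end{conjecture}

The sign is fixed by the dimension of the stable bundle and by the convention for the torsion. It will play no role here.

The formula is a theorem of Milnor for suspensions with constant return time \cite{Mil68}, and of Fried for geodesic flows of hyperbolic manifolds \cite{Fri86}. Fried then asked for which flows it holds, with geodesic and contact flows foremost in mind \cite{Fri87,Fri95}. The locally symmetric case was proved by Moscovici--Stanton and Shen \cite{MS91,She18}. For general Anosov flows the problem is studied in \cite{DGRS20}; see also the survey \cite{She21}.

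In dimension three, S\'anchez-Morgado proved the formula for transitive analytic flows under a condition on the holonomy of a closed orbit \cite{SM96}. Dang, Guillarmou, Rivi\`ere and Shen proved it for volume preserving flows when $b_1(\M)>0$ \cite{DGRS20}, and J\'ez\'equel and Zung obtained a version for transitive pseudo-Anosov flows \cite{JZ24}. In any dimension, $\zeta_{X,\rho}(0)$ is locally constant in $X$ as long as $0$ is not a resonance of the flow acting on twisted forms \cite{DGRS20}. This gives the conjecture near geodesic flows of hyperbolic $3$-manifolds.

On the negative side, for the trivial representation, which is never acyclic, the order of vanishing at zero can jump under time changes \cite{CP20} and under changes of metric \cite{CDDP22}. We know of no earlier counterexample with an Anosov flow and an acyclic unitary representation.

A \emph{time change} of $X$ is a vector field $X/h$ with $h$ smooth and positive. Our result is the following:

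\begin{theorem}\label{main}
The Fried conjecture for Anosov flows is false in every dimension at least three. More precisely, in each such dimension there are a closed oriented manifold $\M$, an Anosov vector field $X$ with orientable invariant bundles, and an acyclic character $\chi$ of finite order, such that:
\begin{enumerate}
\item every positive number equals $|\zeta_{Y,\chi}(0)|$ for some time change $Y$ of $X$;
\item if $\dim\M\geq4$, the flows in (1) can be chosen volume preserving and smoothly conjugate to real analytic flows. There are also such time changes for which $\zeta_{Y,\chi}$ has a zero at the origin, and others for which it has a pole there.
\end{enumerate}
\end{theorem}

So the three dimensional theorems above extend neither to non transitive flows nor to any higher dimension. Our flows are not contact flows, and we do not decide the conjecture for contact or geodesic flows. Nor do we contradict the results of \cite{CD24,BS24}, where the zeta function is corrected by a contribution of the resonant states at zero.

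\vskip .05in
Here is where the examples come from. Chanda and Fenley \cite{CF21} showed that a non transitive Anosov flow can carry a global structure which follows one rule on the attractor and a different rule on the repeller. The two are joined across a transverse torus. Their structure is a foliation, and their basic example is the Franks--Williams flow. We use the same idea on the same flow, with a flat line bundle in place of the foliation. The bundle is trivial around the attractor and non trivial around the repeller. The attractor then contributes a pole to $\zeta$ at the origin and the repeller contributes a zero. These cancel, but the flow can be run at unrelated speeds on the two sets, and the ratio of the speeds survives in $\zeta(0)$. For Morse--Smale flows, cancellations of this kind are excluded in \cite{Fri87} by a hypothesis on the holonomy of the closed orbits.

A volume preserving flow has no attractor and repeller to separate. What we keep is a zero and a pole at the origin which respond differently to a time change. We produce them in the suspension of an explicit Anosov diffeomorphism of $\TT^d$, $d\geq3$, built from a M\"obius transformation of the circle. The use of Blaschke factors to obtain Anosov maps of $\TT^2$ with computable resonances is due to Slipantschuk, Bandtlow and Just \cite{SBJ17}, see also \cite{PS23}. What is new in our maps is a resonance of modulus one which does not come from cohomology. The outcome is a family of time changes $X_t$ with
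$$\zeta_{X_t,\chi}(0)\ =\ \zeta_{X_0,\chi}(0)\cdot\frac{1+c\,t}{1+(c-\frac1d)\,t}$$
for an explicit $c>0$. The flow $X_0$ has constant return time, so the conjecture holds for it by Milnor's theorem. It fails for every small $t\neq0$.

\section{Preliminaries}

A time change of an Anosov flow is Anosov. If $X$ preserves a volume form $\Omega$, then $X/h$ preserves $h\Omega$.

Let $g$ be a diffeomorphism of a closed manifold $\Sigma$ whose periodic points are all hyperbolic, and let $\chi$ be a character of the fundamental group of its mapping torus. For $y\in\Fix g^n$ we write $\chi(y,n)$ for the value of $\chi$ on the orbit of the suspension which starts at $y$ and makes $n$ turns. If the return time is $r$ and $r_n=r+r\circ g+\dots+r\circ g^{n-1}$, then expanding the logarithm of the product over closed orbits gives
\begin{equation}\label{e.log}
\log\zeta(s)\ =\ -\sum_{n\geq1}\frac1n\sum_{y\in\Fix g^n}\chi(y,n)\,e^{-sr_n(y)} .
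\end{equation}
The same formula holds for the closed orbits lying over any invariant subset of $\Sigma$.

We use the following classical facts.

\begin{property}[Lefschetz formula]\label{p.lef}
The sum over $y\in\Fix g^n$ of
$$\chi(y,n)\operatorname{sign}\det(I-D_yg^n)$$
is the alternating sum of the traces of the $n$-th power of the monodromy on the groups $H^j(\Sigma;\chi)$.
\end{property}

\begin{property}[Wang sequence]\label{p.wang}
The character $\chi$ is acyclic on the mapping torus if and only if $1$ is not an eigenvalue of the monodromy on $H^*(\Sigma;\chi)$.
\end{property}

\begin{property}[\cite{Man77}]\label{p.mane}
If $\{Dg^n v\}_{n\in\ZZ}$ is unbounded for every non zero tangent vector $v$, then the nonwandering set of $g$ is hyperbolic. In particular, if $g$ also preserves volume, then it is Anosov.
\end{property}

\noindent
\textbf{The Franks--Williams flow.} Let $A\in SL(2,\ZZ)$ have trace larger than $2$. A DA modification of $A$ at the origin is a diffeomorphism $g$ of the torus, homotopic to $A$ relative to $0$, whose nonwandering set consists of the source $0$ and a hyperbolic attractor. All periodic points of $g$ have positive eigenvalues. Let $\widehat N$ be the mapping torus of $g$, with return time $1$. Let $V$ be a tubular neighborhood of the repelling orbit whose boundary torus $T$ is transverse to the flow, and let $N$ be the closure of $\widehat N\setminus V$.

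\begin{property}[\cite{FW80}, see also \cite{BBY17}]\label{p.fw}
Let $N_+$ be $N$ with the suspension vector field, and let $N_-$ be $N$ with the opposite one. They can be glued by a diffeomorphism of $T$ isotopic to the identity so that the resulting flow is Anosov.
\end{property}

To see the gluing map, take $g$ to be a homothety near $0$. Then $T$ is the quotient of $\RR^2\setminus\{0\}$ by this homothety. The weak stable foliation cuts $T$ in the image of a family of parallel lines, and the gluing map is rotation by a right angle.

Every closed orbit of the glued flow lies in the attractor $\A\subset N_+$ or in the repeller $\R\subset N_-$. The manifold and the invariant bundles are orientable, because they are so on each piece and $T$ is connected.

\section{The flow in dimension three}\label{s.three}

Let $X$ be the vector field on $\M=N_+\cup N_-$ given by Property \ref{p.fw} for
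$$A=\begin{pmatrix}3&1\\2&1\end{pmatrix}.$$

\noindent
\textbf{Construction of $\chi$.} We have $\pi_1(\widehat N)=\ZZ^2\rtimes_A\ZZ$, where the factor $\ZZ$ is generated by the repelling orbit. The character $(m,n)\mapsto(-1)^n$ of $\ZZ^2$ is $A$-invariant. Extend it to a character $\chi_0$ of $\pi_1(\widehat N)$ which is trivial on the factor $\ZZ$. Then $\chi_0$ is trivial on $V$, and hence on $T$. By van Kampen's theorem there is a character $\chi:\pi_1(\M)\to\{\pm1\}$ which is trivial on $N_+$ and equal to $\chi_0$ on $N_-$.

\begin{lemma}\label{l.acyclic}
The character $\chi$ is acyclic.
\end{lemma}

\begin{proof}
A non trivial character of a torus is acyclic. So $H^*(\widehat N;\chi_0)=0$ by Property \ref{p.wang}. The Mayer--Vietoris sequence of $\widehat N=V\cup N$ then shows that restriction gives an isomorphism
\begin{equation}\label{e.mv}
H^*(V;\CC)\oplus H^*(N;\chi_0)\ \longrightarrow\ H^*(T;\CC).
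\end{equation}

Let $\theta$ be the degree one class pulled back from the base circle. The fiber of $N$ is a once punctured torus and $1$ is not an eigenvalue of $A$. Hence $H^*(N;\CC)$ has basis $1,\theta$, and so does $H^*(V;\CC)$. Both restrict injectively to $T$, with the same image. Therefore \eqref{e.mv} remains an isomorphism when $H^*(V;\CC)$ is replaced by $H^*(N;\CC)$. The gluing map acts trivially on $H^*(T;\CC)$, so this new map is the one in the Mayer--Vietoris sequence of $\M=N_+\cup N_-$. It follows that $H^*(\M;\chi)=0$.
\end{proof}

Given $\ell_+,\ell_->0$, choose a smooth positive function $h$ on $\M$ which equals $\ell_+$ on $\A$ and $\ell_-$ on $\R$. Let $Y=X/h$.

\begin{theorem}\label{t.three}
We have
$$\zeta_{Y,\chi}(s)\ =\ \big(1-4e^{-s\ell_+}+e^{-2s\ell_+}\big)\,\frac{1-e^{-s\ell_-}}{1-e^{-s\ell_+}} .$$
In particular $\zeta_{Y,\chi}(0)=-2\ell_-/\ell_+$.
\end{theorem}

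\begin{proof}
The sign in Property \ref{p.lef} is $+1$ at the source of $g$ and $-1$ at all other periodic points.

First take the trivial character. The alternating sum of traces is $2-\tr A^n$, so $g^n$ has $\tr A^n-1$ fixed points other than the source. By \eqref{e.log} the attractor contributes the factor
$$\frac{\det(I-e^{-s\ell_+}A)}{1-e^{-s\ell_+}} .$$

Now take $\chi_0$. The alternating sum of traces is zero and $\chi_0(0,n)=1$. So the sum of $\chi_0(y,n)$ over the fixed points of $g^n$ other than the source is $1$. Reversing the flow does not change these values, since they are $\pm1$. By \eqref{e.log} the repeller contributes the factor $1-e^{-s\ell_-}$.
\end{proof}

This proves Theorem \ref{main} in dimension three. The rest of the article deals with dimension $d+1$, where $d\geq3$ is fixed.

\section{The diffeomorphism $f$}\label{s.diffeo}

Write $\TT=\RR/2\pi\ZZ$ and $z=e^{ix}$ for $x\in\TT$. We regard functions of $x$ as functions of $z$, and denote the mean over the circle by $\langle\,\cdot\,\rangle$. For $\mu\in\CC$ with $|\mu|<1$ let
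$$b(z)=\frac{z+\mu}{1+\bar\mu z},\qquad P(z)=\frac{zb'(z)}{b(z)} .$$
Define $\beta:\TT\to\TT$ by $e^{i\beta(x)}=b(e^{ix})$. It has degree one, and on the circle
$$\beta'\ =\ P\ =\ \frac{1-|\mu|^2}{|z+\mu|^2}\ >\ 0 .$$

\noindent
\textbf{Construction of $f$.} Define $f:\TT^d\to\TT^d$ by
$$f(y_1,\dots,y_d)\ =\ \big(y_2,\ \dots,\ y_d,\ \beta(y_2)+4y_2-2y_3-y_1\big).$$
This is a real analytic diffeomorphism. Its orbits are the sequences of points $(x_{i-1},x_i,\dots,x_{i+d-2})$, $i\in\ZZ$, such that
\begin{equation}\label{e.rec}
E_i(x)\ :=\ x_{i+d-1}+2x_{i+1}-4x_i+x_{i-1}-\beta(x_i)\ =\ 0\quad\text{for all } i .
\end{equation}
Its derivative is $C(P(y_2))$, where $C(P)$ is the companion matrix of the polynomial $p(\lambda)-P\lambda$ and
$$p(\lambda)\ =\ \lambda^d+2\lambda^2-4\lambda+1 .$$
Since $\det C(P)=(-1)^d$, the map $f$ preserves volume. It is homotopic to the linear map $C(1)$, and it equals this map when $\mu=0$.

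\begin{lemma}\label{l.anosov}
The map $f$ is Anosov. Its invariant bundles are orientable, and the unstable one has dimension $d-1$.
\end{lemma}

\begin{proof}
An orbit of $Df$ corresponds to a real sequence $(v_i)$ with
\begin{equation}\label{e.lin}
(4+P(x_i))\,v_i\ =\ v_{i+d-1}+2v_{i+1}+v_{i-1} .
\end{equation}
If the sequence is bounded, then $(4+\min P)\sup|v_i|\leq4\sup|v_i|$, so it vanishes. By Property \ref{p.mane}, $f$ is Anosov for every $\mu$. The invariant bundles vary continuously with $\mu$, and they are constant when $\mu=0$. In that case the characteristic polynomial is $\lambda^d+2\lambda^2-5\lambda+1$, which has exactly one root in the unit disk by Rouch\'e's theorem.
\end{proof}

The matrix $C(0)$ is not a value of $Df$. Nevertheless its eigenvalues will govern the resonances of $f$.

\begin{lemma}\label{l.roots}
The polynomial $p$ has exactly one root $\nu$ in the open unit disk, counted with multiplicity. It satisfies $0<\nu<1/3$ and $-4<p'(\nu)<0$. The only root on the unit circle is $1$, and $p'(1)=d$.
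\end{lemma}

\begin{proof}
We have $p(1)=0$ and $p'(1)=d$. Hence $r^d+2r^2+1<4r$ for $r$ slightly less than $1$, and Rouch\'e's theorem gives exactly one root in the open disk. Since $p(0)=1$ and $p(1/3)=3^{-d}-1/9<0$, this root lies in $(0,1/3)$. The bounds on $p'(\nu)=d\nu^{d-1}+4\nu-4$ follow. A root on the unit circle satisfies $|\lambda^d+2\lambda^2+1|=4$. This forces $\lambda^d=\lambda^2=1$, and then $4\lambda=4$.
\end{proof}

Next we express sums over periodic points as sums of integrals. Fix $n\geq1$ and take indices modulo $n$. Then \eqref{e.rec} defines a map $E=(E_i):\TT^n\to\TT^n$, and $E^{-1}(0)$ is identified with $\Fix f^n$. For $k\in\ZZ^n$ put
$$m_i(k)\ =\ (k_i-k_{i-d+1})+2(k_i-k_{i-1})+(k_i-k_{i+1}).$$

\begin{lemma}\label{l.poisson}
For every smooth function $\phi$ on $\TT^n$,
$$\sum_{x\in\Fix f^n}\frac{\phi(x)}{|\det(I-D_xf^n)|}\ =\ \sum_{k\in\ZZ^n}\int_{\TT^n}\phi(x)\prod_i z_i^{m_i(k)}\,b(z_i)^{k_i}\,dx ,$$
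where $dx$ is the Haar probability measure and $z_i=e^{ix_i}$.
\end{lemma}

\begin{proof}
A vector in the kernel of $DE$ is a periodic solution of \eqref{e.lin}, so it vanishes by the estimate in Lemma \ref{l.anosov}. Hence $E$ is a covering map. The image of the measure $\phi\,dx$ under $E$ has a smooth density, whose value at $0$ is $\sum_{E(x)=0}\phi(x)/|\det D_xE|$. This value is the sum of the Fourier coefficients $\int\phi\,e^{-ik\cdot E}dx$, which are the integrals in the statement.

It remains to check Hill's formula $|\det D_xE|=|\det(I-C_{n-1}\cdots C_0)|$, where $C_i=C(P(x_i))$. The linear map $(V_i)\mapsto(V_{i+1}-C_iV_i)$ of $(\RR^d)^n$ has determinant $\pm\det(I-C_{n-1}\cdots C_0)$. The first $d-1$ components of its $i$-th entry are the differences $V_{i+1}^l-V_i^{l+1}$, $1\leq l<d$. Together with the numbers $v_i=V_{i+1}^1$, these differences form a unimodular system of coordinates on $(\RR^d)^n$. Where the differences vanish we have $V_i=(v_{i-1},\dots,v_{i+d-2})$, and the last component of the $i$-th entry is $(D_xE\,v)_i$. So the map is block triangular, with diagonal blocks $I$ and $D_xE$.
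\end{proof}

\section{Properties of the determinants}\label{s.det}

From now on $\mu\neq0$. Our time changes will be built from the function
$$w(z)\ =\ \frac{\mu z^{-1}+\bar\mu z}{1-|\mu|^2},$$
which is real on the circle. We view it as a function on $\TT^d$ through the coordinate $y_2$, and write $w_n$ for its Birkhoff sums under $f$.

Following Ruelle \cite{Rue76}, we will factor the zeta function using exterior powers. For $0\leq j\leq d$ and $u\in\CC$ let
$$S_{j,n}(u)=\sum_{x\in\Fix f^n}\frac{e^{uw_n(x)}\,\tr\ext^jD_xf^n}{|\det(I-D_xf^n)|},\qquad
D_j(\xi,u)=\exp\Big(-\sum_{n\geq1}\frac{\xi^n}{n}S_{j,n}(u)\Big).$$
Only one entry of $C(P)$ depends on $P$, so there are real matrices $L_j,R_j$ with
$$\ext^jC(P)\ =\ L_j+P\,R_j .$$

The next result is a case of the general theory of analytic hyperbolic maps \cite{Fri95}. We give a direct proof, using weighted Fourier series in the manner of \cite{FR06,SBJ17}.

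\begin{proposition}\label{p.entire}
Each $D_j$ extends to an entire function on $\CC^2$.
\end{proposition}

\begin{proof}
The matrix function $G(z)=e^{uw(z)}(L_j+P(z)R_j)$ is holomorphic in the annulus $|\mu|<|z|<1/|\mu|$. For $k=(k_0,\dots,k_d)\in\ZZ^{d+1}$ define
$$\Gamma(k)\ =\ \big\langle z^{\,4k_{d-1}-k_0-2k_{d-2}-k_d}\;b^{\,k_{d-1}}\,G\big\rangle .$$
Apply Lemma \ref{l.poisson} to $\phi=\tr\big(G(z_{n-1})\cdots G(z_0)\big)$. Each integral splits into one variable integrals, and we get
\begin{equation}\label{e.trace}
S_{j,n}(u)\ =\ \sum_{k\in\ZZ^n}\tr\big(\Gamma_{n-1}\cdots\Gamma_0\big),\qquad\Gamma_i=\Gamma(k_{i-d+1},\dots,k_{i+1}).
\end{equation}

Fix $\delta>0$ with $|\mu|<e^{-\delta}$. There is $\delta'>0$ such that $|b|\leq e^{-\delta'}$ on $|z|=e^{-\delta}$ and $|b|\geq e^{\delta'}$ on $|z|=e^{\delta}$. In the integral defining $\Gamma(k)$, move the contour to the first circle if $k_{d-1}>0$, and to the second if $k_{d-1}<0$. Leave it in place if $k_{d-1}=0$. In all three cases $\|\Gamma(k)\|\leq B e^{-Q(k)}$, where $B$ is locally bounded in $u$ and
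$$Q(k)\ =\ \delta\big(4|k_{d-1}|-|k_0|-2|k_{d-2}|-|k_d|\big)+\delta'|k_{d-1}| .$$
This is a linear form in the numbers $|k_i|$ whose coefficients add up to $\delta'$. A linear form whose coefficients add up to zero telescopes. So there is a function $\psi$ on $\ZZ^d$ with
$$Q(k)\ =\ \frac{\delta'}{d+1}\sum_{i=0}^d|k_i|\ +\ \psi(k_0,\dots,k_{d-1})-\psi(k_1,\dots,k_d).$$

Let $K_u$ be the operator on $\ell^2(\ZZ^d)\otimes\ext^j\CC^d$ whose block from $(k_0,\dots,k_{d-1})$ to $(k_1,\dots,k_d)$ is
$$e^{\psi(k_0,\dots,k_{d-1})-\psi(k_1,\dots,k_d)}\,\Gamma(k),$$
all other blocks being zero. The norms of the blocks are summable, locally uniformly in $u$. So $K_u$ is a holomorphic family of trace class operators. The factors involving $\psi$ cancel along closed paths, so \eqref{e.trace} says that $S_{j,n}(u)=\tr K_u^n$. Therefore $D_j(\xi,u)$ is the Fredholm determinant $\det(I-\xi K_u)$, which is entire.
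\end{proof}

We now compute the traces exactly, to first order in $u$.

\begin{proposition}\label{p.traces}
Let $\kappa=-2|\mu|^2/(1-|\mu|^2)$. For all $n\geq1$,
\begin{align*}
S_{j,n}(0)&=\tr(L_j+R_j)^n+\sum_{q\geq1}(\mu^{qn}+\bar\mu^{qn})\tr L_j^n,\\
\tfrac1nS_{j,n}'(0)&=\kappa\tr\big((L_j+R_j)^{n-1}R_j\big)+\sum_{q\geq1}(\mu^{qn}+\bar\mu^{qn})\tr\big(L_j^{n-1}(qL_j+R_j)\big).
\end{align*}
\end{proposition}

\begin{proof}
For $\epsilon\in\{0,1\}$ let
$$I_\epsilon\ =\ \sum_{x\in\Fix f^n}\frac{z_0^{-\epsilon}\,\tr\ext^jD_xf^n}{|\det(I-D_xf^n)|} .$$
Then $S_{j,n}(0)=I_0$. The trace and the determinant are real and constant along orbits, so
\begin{equation}\label{e.der}
\tfrac1nS'_{j,n}(0)\ =\ 2\operatorname{Re}\frac{\mu I_1}{1-|\mu|^2} .
\end{equation}
By Lemma \ref{l.poisson}, $I_\epsilon$ is a sum over $k\in\ZZ^n$ of traces of products of $n$ matrices. The $i$-th factor is
$$\big\langle z^{\,m_i(k)-\epsilon_i}\;b^{\,k_i}\,(L_j+PR_j)\big\rangle ,$$
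where $\epsilon_0=\epsilon$ and $\epsilon_i=0$ for $i\neq0$.

\begin{claim}
Only constant sequences $k$ contribute. If $\epsilon=1$, the constant is non negative.
\end{claim}

\begin{proof}
For $q>0$ the functions $b^q$ and $Pb^q=z(b^q)'/q$ are holomorphic on the closed unit disk. So the $i$-th factor vanishes if $k_i>0$ and $m_i(k)>\epsilon_i$. By complex conjugation it also vanishes if $k_i<0$ and $m_i(k)<\epsilon_i$. Consider a sequence $k$ for which no factor vanishes.

Suppose that $\max k>0$ and that the maximum is attained at $i$. The three terms of $m_i(k)$ are non negative and their sum is at most $1$. The middle term is even, so $k_{i-1}=k_i$. Repeating this we find that $k$ is constant.

Suppose that $\min k<0$ and that the minimum is attained at $i$. The three terms of $m_i(k)$ are non positive and their sum is at least $\epsilon_i$. So $k_{i-1}=k_i$ and $\epsilon_i=0$. Repeating this we find that $k$ is constant and $\epsilon=0$.

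In the remaining case $k=0$.
\end{proof}

For constant $k$ all the $m_i(k)$ vanish. We have $\langle P\rangle=1$ and $\langle z^{-1}P\rangle=-\bar\mu$. Since $b(0)=\mu$ and $b'(0)=1-|\mu|^2$, for $q\geq1$ we also have
\begin{align*}
\langle b^q\rangle&=\mu^q, & \langle z^{-1}b^q\rangle&=q\mu^{q-1}(1-|\mu|^2),\\
\langle Pb^q\rangle&=0, & \langle z^{-1}Pb^q\rangle&=\mu^{q-1}(1-|\mu|^2).
\end{align*}
The means of $b^{-q}$ and $Pb^{-q}$ are the conjugates of those of $b^q$ and $Pb^q$. Summing over the constant sequences gives the formula for $I_0$, and
$$I_1\ =\ -\bar\mu\tr\big((L_j+R_j)^{n-1}R_j\big)+(1-|\mu|^2)\sum_{q\geq1}\mu^{qn-1}\tr\big(L_j^{n-1}(qL_j+R_j)\big).$$
Now use \eqref{e.der}.
\end{proof}

Summing over $n$, first for small $\xi$ and then by analytic continuation, we obtain
\begin{equation}\label{e.prod}
D_j(\xi,0)\ =\ \det\big(I-\xi\,\ext^jC(1)\big)\prod_{q\geq1}\det(I-\xi\mu^qL_j)\det(I-\xi\bar\mu^qL_j)
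\end{equation}
and
\begin{equation}\label{e.var}
\begin{split}
\frac{\partial_uD_j(\xi,0)}{D_j(\xi,0)}\ =\ &-\kappa\,\xi\tr\big((I-\xi\,\ext^jC(1))^{-1}R_j\big)\\
&-\sum_{q\geq1}\ \sum_{\eta=\mu^q,\,\bar\mu^q}\xi\eta\,\tr\big((I-\xi\eta L_j)^{-1}(qL_j+R_j)\big).
\end{split}
\end{equation}

\section{The value at zero depends on the time change}\label{s.value}

The eigenvalues of $L_j$ are the products of $j$ roots of $p$, and the product of all $d$ roots is $(-1)^d$. By Lemma \ref{l.roots}, the largest modulus of such a product is $1/\nu$, and it is attained exactly twice. One must take the $d-2$ roots outside the unit circle, either with or without the root $1$. Thus
$$\Theta\ =\ (-1)^d/\nu$$
is a simple eigenvalue of $L_{d-2}$ and of $L_{d-1}$. All other eigenvalues of all the $L_j$ have smaller modulus.

\vskip .05in
\noindent
\textbf{Choice of $\mu$.} Choose a root of unity $\xi_0$ with $\xi_0^4\neq1$ such that $\omega=\xi_0^2$ satisfies
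\begin{equation}\label{e.generic}
\det\big(I-\omega\,\ext^jC(1)^2\big)\neq0\qquad\text{for }0\leq j\leq d .
\end{equation}
Only finitely many roots of unity are excluded. Put $\mu=1/(\xi_0\Theta)$, so that $|\mu|=\nu$. Finally let
$$c_{d-1}=1-\frac1{p'(\nu)},\qquad c_{d-2}=c_{d-1}-\frac1d .$$
Lemma \ref{l.roots} gives $c_{d-1}>5/4$ and $c_{d-2}>11/12$.

\begin{lemma}\label{l.local}
We have $D_j(-\xi_0,0)\neq0$ for all $j$, and $D_j(\xi_0,0)\neq0$ for $j\neq d-2,d-1$. For $j=d-2,d-1$ there is $B_j\neq0$ such that
$$D_j(\xi_0e^{-s},u)\ =\ B_j\,(s-c_ju)+O(|s|^2+|u|^2).$$
\end{lemma}

\begin{proof}
By \eqref{e.generic} the first factor of \eqref{e.prod} does not vanish at $\pm\xi_0$. The infinite product can vanish on the unit circle only through a factor with $q=1$ and the eigenvalue $\Theta$. So it has no zeros there unless $j$ is $d-2$ or $d-1$, in which case its zeros there are $\xi_0$ and $\bar\xi_0$. The four points $\pm\xi_0,\pm\bar\xi_0$ are distinct. This proves the first assertion. It also shows that $D_j(\xi_0e^{-s},0)=B_js+O(s^2)$ with $B_j\neq0$ for $j=d-2,d-1$.

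For these two values of $j$, let $\Pi$ be the spectral projection of $L_j$ at $\Theta$. Let $\Theta_j(P)$ be the eigenvalue of $L_j+PR_j$ which continues $\Theta$ for small $P$, so that $\Theta_j'(0)=\tr(\Pi R_j)$. The only term of \eqref{e.var} which is singular at $\xi_0$ is the one with $q=1$ and $\eta=\mu$. At $\xi=\xi_0e^{-s}$ we have $\xi\mu\Theta=e^{-s}$, and this term equals
$$-\frac{\xi\mu}{1-\xi\mu\Theta}\big(\Theta+\Theta_j'(0)\big)+O(1)\ =\ -\frac1s\Big(1+\frac{\Theta_j'(0)}{\Theta}\Big)+O(1).$$
Therefore $\partial_uD_j(\xi_0,0)=-B_j\big(1+\Theta_j'(0)/\Theta\big)$.

Let $\lambda_\nu(P)$ and $\lambda_1(P)$ be the roots of $p(\lambda)-P\lambda$ which continue $\nu$ and $1$. Their logarithmic derivatives at $P=0$ are $1/p'(\nu)$ and $1/p'(1)=1/d$. The product of all the roots does not depend on $P$, so
$$\Theta_{d-1}=\frac{(-1)^d}{\lambda_\nu},\qquad\Theta_{d-2}=\frac{(-1)^d}{\lambda_\nu\lambda_1} .$$
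Hence $1+\Theta_j'(0)/\Theta=c_j$ in both cases.
\end{proof}

\noindent
\textbf{The flows $X_t$.} Let $F=f^2$. It preserves the orientations of $\TT^d$ and of both invariant bundles. Let $\M$ be the mapping torus of $F$, with suspension vector field $X$ of return time $2$ and flow coordinate $\sigma\in[0,2]$. Let $\chi$ be the character obtained by projecting to the base circle and sending its positive generator to $\omega$. Since $F$ is homotopic to the real matrix $C(1)^2$, Property \ref{p.wang} and \eqref{e.generic} show that $\chi$ is acyclic.

On the circle $|w|\leq2\nu/(1-\nu^2)<3/4$. So for $|t|\leq4/3$ the function $1+tw$ is positive, and so is
$$r_t\ =\ 2+t\,(w+w\circ f).$$
Choose a smooth function $\varphi\geq0$ with compact support in $(0,2)$ and integral $1$, whose maximum is so close to $1/2$ that
$$h_t(y,\sigma)\ =\ 1+\big(r_t(y)-2\big)\varphi(\sigma)$$
is positive for all these $t$. Let $X_t=X/h_t$. This is a volume preserving Anosov vector field with orientable invariant bundles, and $X_0=X$. Its return time to $\TT^d$ is $r_t$. So it is smoothly conjugate to the suspension of the analytic map $F$ under the analytic function $r_t$, which is a real analytic flow.

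\begin{theorem}\label{t.high}
The number $\zeta_{X_0,\chi}(0)$ is finite and non zero. If $|t|\leq4/3$ and $t\neq-1/c_{d-2}$, then $\zeta_{X_t,\chi}$ is holomorphic at the origin and
$$\zeta_{X_t,\chi}(0)\ =\ \zeta_{X_0,\chi}(0)\cdot\frac{1+c_{d-1}t}{1+c_{d-2}t} .$$
If $t=-1/c_{d-2}$, then $\zeta_{X_t,\chi}$ has a pole at the origin.
\end{theorem}

\begin{proof}
Put $\xi=\xi_0e^{-s}$ and $u=-st$. By \eqref{e.log}, for $\operatorname{Re}s$ large,
$$\log\zeta_{X_t,\chi}(s)\ =\ -\sum_{n\geq1}\frac{\xi^{2n}}n\sum_{x\in\Fix f^{2n}}e^{uw_{2n}(x)} .$$
The map $f^{2n}$ preserves the orientation of an unstable bundle of dimension $d-1$. Hence at each of its fixed points
$$|\det(I-Df^{2n})|\ =\ (-1)^{d-1}\det(I-Df^{2n})\ =\ \sum_j(-1)^{d-1-j}\tr\ext^jDf^{2n}.$$
So the inner sum above is $\sum_j(-1)^{d-1-j}S_{j,2n}(u)$. Since $1+tw>0$, the series defining $\log D_j(\pm\xi,u)$ converge for $\operatorname{Re}s$ large. Their sum is $-\sum_n\xi^{2n}S_{j,2n}(u)/n$. Therefore
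$$\zeta_{X_t,\chi}(s)\ =\ \prod_{j=0}^d\Big(D_j(\xi_0e^{-s},-st)\,D_j(-\xi_0e^{-s},-st)\Big)^{(-1)^{d-1-j}} .$$
By Proposition \ref{p.entire} this identity gives the meromorphic continuation to $\CC$.

By Lemma \ref{l.local}, all factors but two are non zero at $s=0$, and their values there do not depend on $t$. The other two give
$$\frac{D_{d-1}(\xi_0e^{-s},-st)}{D_{d-2}(\xi_0e^{-s},-st)}\ =\ \frac{B_{d-1}(1+c_{d-1}t)\,s+O(s^2)}{B_{d-2}(1+c_{d-2}t)\,s+O(s^2)} .$$
As $c_{d-1}\neq c_{d-2}$, the two linear terms never vanish together. All the assertions follow by letting $s\to0$.
\end{proof}

\noindent
\textbf{Conclusion:} Lemma \ref{l.acyclic} and Theorem \ref{t.three} give Theorem \ref{main} in dimension three. In dimension $d+1\geq4$, the interval with endpoints $-1/c_{d-2}$ and $-1/c_{d-1}$ is contained in $(-4/3,0)$. By Theorem \ref{t.high}, the function $\zeta_{X_t,\chi}$ has a pole at the origin at the first endpoint and a zero at the second. In between, $|\zeta_{X_t,\chi}(0)|$ takes every positive value. The torsion $\tau_\chi(\M)$ is the same for all these flows. This proves Theorem \ref{main}. $\square$

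\end{document}
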